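\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\X}{\mathfrak X}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\Q}{\mathbf Q}
\newcommand{\g}{\mathbf g}
\newcommand{\hh}{\mathbf h}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\gac}{\mathring\gamma}
\newcommand{\chib}{\underline\chi}
\newcommand{\chih}{\widehat\chi}
\newcommand{\Lie}{\mathcal L}
\newcommand{\tf}[1]{(#1)^{\wedge}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
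\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The $C^\infty$-null gluing problem]{The $C^\infty$-null gluing problem:\\ Removing the higher-order obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the null gluing problem for the Einstein vacuum equations to infinite order. For smooth data close to Minkowski, all derivatives of the metric can be glued at once, up to the $10$ charges of energy, linear momentum, angular momentum and centre of mass. In particular, the $10$ further charges found by Sansom at third order do not obstruct the nonlinear problem. If the energy increases sufficiently between the two spheres, no obstruction remains. Both statements follow from a theorem without smallness assumptions: a gluing of first-order data with surjective linearisation can be perturbed to a gluing of all derivatives. The higher derivatives are adjusted by high-frequency gravitational waves that are almost tangent to the null hypersurface.
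\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $4$-dimensional Lorentzian manifold $(\mathcal M,\g)$ is a vacuum spacetime if
\begin{equation}\label{EVE}
\Ric(\g)=0 .
\end{equation}
Initial data for \eqref{EVE} may be posed on a spacelike hypersurface, or on two intersecting null hypersurfaces \cite{Ren,Luk}. In either case they satisfy constraint equations, and a gluing problem asks whether two solutions of the constraints can be joined by a third. The spacelike construction of Corvino and Schoen \cite{Cor,CS} has $10$ obstructions and produces smooth data. The known constructions along a null hypersurface match only finitely many derivatives of the metric.

\subsection{The null gluing problem}

The $C^N$-null gluing problem prescribes the $N$-jet of a vacuum metric on each of two spheres $S_1$ and $S_2$. It asks for a solution of the null structure equations, along a null hypersurface $\HH$ from $S_1$ to $S_2$, which attains both jets. One is allowed to move $S_2$ slightly along its ingoing null hypersurface. The following results are known.

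\begin{itemize}
\item Aretakis, Czimek and Rodnianski \cite{ACR1,ACR2,ACR3} solved the $C^2$ problem near Minkowski up to $10$ charges $\Q=(\mathbf E,\mathbf P,\mathbf L,\mathbf G)$. They also obtained higher finite orders for a different problem, in which two null hypersurfaces are used.
\item Czimek and Rodnianski \cite{CR} removed these $10$ obstructions at order $C^2$, under a positivity condition on the difference of the charges. They use the quadratic effect of a high-frequency seed.
\item Sansom \cite{San} solved the $C^3$ problem near Minkowski up to $20$ charges, namely $\Q$ and $10$ third-order charges $(\mathbf U,\mathbf V)$.
\item Chru\'sciel, Cong and Gray \cite{CC,CCG2} analysed the linearised problem at every finite order. Obstructions beyond $\Q$ appear for $N\geq3$ when the background mass vanishes. In \cite{CCG3} they prove nonlinear $C^N$ gluing, for each finite $N$, near backgrounds of nonzero mass. They note that this does not produce smooth spacetimes.
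\item Kehle and Unger \cite{KU} and Czimek \cite{Cz} proved large-data $C^2$ gluing theorems for Kerr horizons. The question whether \cite{CR} extends to higher transverse derivatives is raised in \cite{KU}.
\end{itemize}

\subsection{The $C^\infty$-null gluing problem}

We treat $N=\infty$. Our main result is the following.

\begin{theorem}[$C^\infty$-null gluing, version 1]\label{thm:v1}
Let $\X_1$ be smooth sphere data of infinite order on $S_1$, whose first-order part is $\varepsilon$-close to that of the Minkowski sphere of radius $1$. Let $\tilde S_2$ be a sphere in a smooth vacuum spacetime which, near $\tilde S_2$, is $\varepsilon$-close to Minkowski near the sphere of radius $2$. For $\varepsilon$ small the following hold.
\begin{enumerate}
\item[(a)] The data $\X_1$ can be null glued to all orders to a sphere perturbation of $\tilde S_2$, up to the $10$ charges $\Q$.
\item[(b)] There is a constant $C$ such that the gluing can be done exactly whenever the differences of the charges on $\tilde S_2$ and $S_1$ satisfy
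$$\Delta\mathbf E\geq C\big(|\Delta\mathbf P|+|\Delta\mathbf L|+|\Delta\mathbf G|+\varepsilon^2\big).$$
\end{enumerate}
\end{theorem}

\begin{remark}
Closeness is measured in one fixed $C^r$ norm. The transverse derivatives of order $\geq2$ on $S_1$ are arbitrary and need not be small, so no condition is placed on $\mathbf U$ and $\mathbf V$. Already at order three, (a) lowers the number of obstructions from $20$ to $10$, and (b) lowers it to $0$. This is consistent with the linear conservation of $(\mathbf U,\mathbf V)$, because our seeds are small in $C^1$ but not in the norms of \cite{San}. In contrast to \cite{San}, we work only with smooth data, and we make no attempt to optimise $r$.
\end{remark}

Section \ref{sec:statement} gives the precise version, with an explicit cone of admissible charges in (b). It also contains the large-data result behind it, Theorem \ref{thm:general}.

\subsection{Sketch of the proof}

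We glue one transverse derivative at a time. The $N$-th step must change the seed by little in a norm whose order tends to infinity with $N$.

Consider a high-frequency beam of gravitational waves which crosses $\HH$ at an angle $M^{-1}$ and carries shear of size $\delta$. Its linear effect on the far sphere is negligible. Its quadratic effect is that of null dust, and changes the $j$-th transverse derivative by $O(\delta^2M^{2j})$. For $\delta=M^{-N}$ and $M\to\infty$, only the $N$-th derivative is changed, while the seed tends to zero in $C^{N-1}$.

We compute this change explicitly. After a further small modification of the seed, it can be given any value. The remaining errors are arbitrarily small. They are removed on another part of $\HH$ by the implicit function theorem, using that the gluing problem is underdetermined elliptic at every order. Since the two mechanisms act in different places, the implicit function theorem is applied with constants independent of the frequency.

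The idea of breaking linear conservation laws with high-frequency seeds is due to \cite{CR}, and the effective null dust goes back to \cite{Isa,CB}. An elliptic structure in null gluing was found for the wave equation in \cite{Are}. Our first-order analysis at Minkowski adapts \cite{ACR2,CR}. The condition $\varepsilon^2\ll\Delta\mathbf E$ has a spacelike counterpart in the work of Mao, Oh and Tao \cite{MOT}. The new ingredients are the almost tangential beams, the ellipticity at all orders on arbitrary backgrounds, and the iteration.

Section \ref{sec:prelim} fixes the setting, and Section \ref{sec:statement} states the theorems. Section \ref{sec:proof} derives them from three propositions, which are proved in Sections \ref{sec:ell}, \ref{sec:beams} and \ref{sec:first}. Appendix \ref{app} derives the hierarchy of transport equations.

\section{Preliminaries}\label{sec:prelim}

All data are smooth. A prime denotes $\partial_v$ and a dot denotes a linearisation. A hat, or $\tf{\,\cdot\,}$, denotes the symmetric tracefree part. Points $x\in\Sp$ are unit vectors in $\R^3$, and $\gac$ is the round metric.

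\subsection{Sphere data}

Let $S$ be a spacelike sphere parametrised by $\Sp$, with a null normal $L$. The geodesics tangent to $L$ span a null hypersurface $\HH$ with affine parameter $v$. On each level set $S_v$ let $\underline L$ be the null normal with $\g(L,\underline L)=-1$, and let $u$ be the affine parameter along $\underline L$. In these Gaussian null coordinates \cite{MI},
\begin{equation}\label{metric}
\begin{gathered}
\g=-2\,du\,dv+F\,dv^2+q_{AB}(dx^A+b^Adv)(dx^B+b^Bdv),\\
F=\partial_uF=0\quad\text{and}\quad b=0\quad\text{on }\HH=\{u=0\}.
\end{gathered}
\end{equation}
The Minkowski metric $\mfm$ has $F=b=0$ and $q=(v-u/2)^2\gac$. On $\HH$ we write
$$q=\phi^2\,\gac\,e^{k},\qquad \chi=\tfrac12q',\qquad \chib=\tfrac12\partial_uq,\qquad \zeta=-\tfrac12q\,\partial_ub,\qquad y_j=\tf{q^{-1}\partial_u^jq}.$$
The \emph{seed} $k$ is a $\gac$-symmetric tracefree endomorphism. Conjugation by $e^{k/2}$ identifies each $y_j$ with a section of the same fixed bundle as $k$. We set
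$$Z_N=(\phi,\phi',\zeta,\tr\chib,y_1,\dots,y_N),\qquad\text{with \emph{weights} }(0,0,1,2,2,4,\dots,2N).$$
The fields $k$ and $k'$ have weight $0$, and an angular derivative has weight $1$.

\begin{definition}
\emph{Sphere data} $\X$ consist of arbitrary smooth fields $\partial_v^ik$ ($i\geq0$) and $\phi>0,\phi',\zeta,\tr\chib,y_j$ ($j\geq1$) on $\Sp$. The \emph{first-order part} of $\X$ is $(k,k',Z_1)$.
\end{definition}

\subsection{Characteristic seed and hierarchy}

Let $K$ be the Gauss curvature of $q$. Let $\nabla_v$ be parallel transport along the generators, so that $\nabla_v\Gamma=\Gamma'+[\chi,\Gamma]$ on endomorphisms. A \emph{formal solution} is a power series in $u$ of the form \eqref{metric} with vanishing Ricci tensor.

\begin{lemma}\label{lem:hier}
A seed on $[v_1,v_2]\times\Sp$, together with values of all $Z_N$ on one sphere, determines a unique formal solution as long as $\phi>0$. It is found by integrating successively
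\begin{align}
\phi''&=-\tfrac12|\chih|^2\phi,\label{h1}\\
(\phi^2\zeta)'&=\phi^2\big(\Div\chih-\tfrac12\nabla\tr\chi\big),\label{h2}\\
(\phi^2\tr\chib)'&=\phi^2\big(-K-\Div\zeta+|\zeta|^2\big),\label{h3}\\
\nabla_v(\phi\,\widehat{\chib})&=\phi\big(-\tfrac12\tr\chib\,\chih-\tf{\nabla\zeta}+\tf{\zeta\otimes\zeta}\big),\label{h4}\\
\nabla_v(\phi\,y_j)&=P_j\qquad(j\geq2).\label{h5}
\end{align}
Here $P_j$ is a polynomial of weight at most $2j$ in $k,k',Z_{j-1}$ and their angular derivatives, with coefficients smooth in $x$ and the fields of weight $0$. The derivatives $\partial_u^j\g|_\HH$, $j\leq N$, are expressions of the same kind in $k,k',Z_N$.
\end{lemma}

The proof is in Appendix \ref{app}; see also \cite{MS} for existence. By the lemma, sphere data are equivalent to the Taylor series of a vacuum metric at $S$ in the gauge \eqref{metric}. The $C^3$-sphere data of \cite{San} consist of the $3$-jet together with quantities describing the double null gauge. Two features of the hierarchy will be used repeatedly.

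First, no $v$-derivative of the seed beyond $k'$ occurs. So $Z_N$ depends continuously on $(k,k')$ in norms that take the supremum in $v$ and count only angular derivatives.

Second, in local coordinates the equations are homogeneous in the weights. Indeed, \eqref{EVE} and \eqref{metric} are preserved by $(u,v,x)\mapsto(M^{-2}u,v,M^{-1}x)$ combined with a constant rescaling of $\g$. Suppose that we perturb a solution and keep only the terms whose whole weight is carried by the perturbation, with coefficients evaluated on the generator through $x_0$. We then obtain the hierarchy on $\R^2$ for perturbations of the plane wave
\begin{equation}\label{pw}
\g_0=-2\,du\,dv+q_{AB}(v,x_0)\,dx^Adx^B ,
\end{equation}
which is vacuum by \eqref{h1}. We call this \emph{freezing}. It is Penrose's plane wave limit \cite{Pen}.

\begin{definition}
$\X_1$ is \emph{null glued} to $\X_2$ if there is a smooth Lorentzian metric near a null hypersurface $\HH\cong[0,1]\times\Sp$ with two properties. Its Ricci tensor vanishes to infinite order on $\HH$. The two boundary spheres, with suitable parametrisations and future null normals tangent to $\HH$, carry the data $\X_1$ and $\X_2$.
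\end{definition}

\subsection{Sphere perturbations and charges}

Let $\g_2$ be a smooth vacuum metric of the form \eqref{metric} on $\mathcal D=\{|u|<\delta_0,\ |v-2|<\delta_0\}\times\Sp$, where $0<\delta_0<1$. For a small function $f$ let $S_2(f)=\{u=f(x),\,v=2\}$, with null normal $L_f$ normalised by $\g_2(L_f,\partial_u)=-1$. We write $\X_2(f)$ for its sphere data. We write $k_f$ for the seed of the null hypersurface generated by $L_f$, with $v=2$ on $S_2(f)$.

Following \cite{CR}, put
$$\mathfrak B=\tfrac12\phi^3(\nabla\tr\chi+\tr\chi\,\zeta),\qquad \mathfrak M=\phi^3\big(K+\tfrac12\tr\chi\tr\chib\big)-\phi\Div\mathfrak B .$$
The charges $\Q=(\mathbf E,\mathbf P,\mathbf L,\mathbf G)\in\R^{10}$ are the following integrals in the round measure, where $\mathbf e_i$ is the standard basis of $\R^3$:
$$\mathbf E=\int\mathfrak M,\quad \mathbf P^i=\int x^i\mathfrak M,\quad \mathbf L^i=\int\mathfrak B(\mathbf e_i\times x),\quad \mathbf G^i=\int\mathfrak B(\operatorname{grad}_{\gac}x^i).$$
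Let $\OO_0$ be the $10$-dimensional space of changes of sphere data which add an $l=1$ one-form to $\zeta$ and an $l\leq1$ function to $\tr\chib$.

A massless particle with momentum $\pi$, which crosses the Minkowski light cone at the point $vx$, has Poincar\'e charges
$$\mathbf q(v,x,\pi)=\big(|\pi|,\ \pi,\ v\,x\times\pi,\ v\pi-v|\pi|x\big).$$
Let $\mathcal C$ be the interior of the convex cone generated by these vectors for $1<v<2$. They span $\R^{10}$, so $\mathcal C$ is not empty. Averaging over rotations shows that $(1,0,0,0)\in\mathcal C$.

\subsection{The matching map}\label{sec:match}

Fix $\X_1$, $\g_2$ and a number $0<\eta<\delta_0/10$. Put
$$v_*=1+3\eta,\qquad J=(1+\eta,1+2\eta),\qquad I=(v_*+\eta/2,\,2-\eta/2).$$
Fix a cutoff $\varrho_-(v)$ equal to $1$ for $v\leq v_*+\eta/2$ and to $0$ for $v\geq v_*+\eta$. Fix a cutoff $\varrho_+(v)$ equal to $1$ for $v\geq2-\eta/2$ and to $0$ for $v\leq2-\eta$. A \emph{configuration} $z=(k^-,w_0,w_1,Y,k^0,f)$ consists of the following.
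\begin{itemize}
\item A seed $k^-$ on $[1,1+5\eta]$ whose Taylor series at $v=1$ is that of $\X_1$. With $\X_1$ it determines the \emph{left solution}.
\item Functions $w_0$ and $w_1>-1$, and a vector field $Y$ on $\Sp$. They define the change of affine parametrisation
$$\Psi(v,x)=\big(v+w_0(x)+(v-v_*)w_1(x),\ \exp_xY(x)\big).$$
Let $k^\Psi$ and $Z_N^\Psi$ describe the left solution in the new parametrisation.
\item A seed $k^0$ supported in $\overline I$, and a perturbation function $f$.
\end{itemize}
The \emph{middle solution} on $[v_*,2]$ has seed $\varrho_-k^\Psi+k^0+\varrho_+k_f$ and initial values $Z_N^\Psi(v_*)$. We call $z$ \emph{admissible} if
\begin{itemize}
\item $\Psi$ embeds $[v_*,v_*+\eta]\times\Sp$ in $(1+2\eta,1+5\eta)\times\Sp$, and $k_f$ is defined on $[2-\eta,2]$;
\item $\phi>0$ for both solutions, and $\tr\chi>0$ on $\overline J\times\Sp$.
\end{itemize}
This is an open condition when $k^-$ is measured in $C^1$ and the other entries in $C^2$. The \emph{matching map} is
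$$\GG_N(z)=Z_N(\text{middle solution at }v=2)-Z_N(\X_2(f)).$$

Let $\OO$ be a finite-dimensional space of smooth changes of $(\zeta,\tr\chib,y_1)$. Suppose that $\GG_N(z)\in\OO$ for every $N$, with common value $o$. Then $\X_1$ is null glued to $\X_2(f)+o$. Indeed, the middle solution agrees with the reparametrised left solution near $v=v_*$ by uniqueness, and its seed is $k_f$ near $v=2$. Borel's lemma turns the resulting formal solution into a smooth metric.

\begin{definition}\label{def:reg}
An admissible $z$ is \emph{regular of order $N$ modulo $\OO$} if $\GG_N(z)\in\OO$, and no nonzero smooth section is $L^2$-orthogonal both to $\OO$ and to all $D\GG_N(z)\dot z$. Here $\dot z$ ranges over smooth variations with $\dot k^-$ supported in $J$ and $\dot k^0$ supported in $I$.
\end{definition}

\section{Precise statement of the main theorems}\label{sec:statement}

\begin{theorem}[$C^\infty$-null gluing near Minkowski]\label{thm:main}
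There is an integer $r$ with the following property. Assume that $\|\g_2-\mfm\|_{C^r(\mathcal D)}\leq\varepsilon$. Assume also that the first-order part of $\X_1$ is within $\varepsilon$ in $C^r(\Sp)$ of that of $\mfm$ on $\{u=0,v=1\}$.
\begin{enumerate}
\item[(a)] If $\varepsilon$ is small, depending on $\delta_0$, there are a smooth $f$ and $o\in\OO_0$ with $\|f\|_{C^2}+|o|\lesssim\varepsilon$ such that $\X_1$ is null glued to $\X_2(f)+o$. If the charges $\Q$ of $\X_2(f)+o$ and $\X_2(f)$ agree, then $o=0$.
\item[(b)] For each compact $\mathcal K\subset\mathcal C$ there is $c_0=c_0(\mathcal K,\delta_0)>0$ such that, if $\varepsilon\leq c_0$ and
$$\Q(\X_2(0))-\Q(\X_1)\in\mu\,\mathcal K\quad\text{for some }\mu\geq\varepsilon^2/c_0,$$
then $\X_1$ is null glued to $\X_2(f)$ for a smooth $f$ with $\|f\|_{C^2}\lesssim\varepsilon$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:v1}(b) is the case where $\mathcal K$ is a small neighbourhood of $(1,0,0,0)$. We do not claim that the condition in (b) is necessary. The next theorem involves no smallness.

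\begin{theorem}[First-order gluing implies $C^\infty$ gluing]\label{thm:general}
Let $\X_1$ and $\g_2$ be arbitrary, and let $z$ be regular of order $1$ modulo $\OO$. Then there is a smooth admissible configuration $z_\infty$ with $\GG_N(z_\infty)\in\OO$ for all $N$. Its entry $k^-$ can be taken arbitrarily close to that of $z$ in $C^1$, and its other entries arbitrarily close in any given $C^m$.
\end{theorem}

\begin{remark}[Smooth spacetimes]
Suppose that $o=0$ and that $\X_1$ is induced by a smooth vacuum metric $\g_1$. Extend $\HH$ slightly into the two given spacetimes. Solve the characteristic problem to the future of $\HH$ and of the ingoing hypersurface through $S_1$. Solve it also to the past of $\HH$ and of the ingoing hypersurface through $S_2(f)$. Smooth solutions exist in one-sided neighbourhoods of $\HH$ by \cite{Luk}. Their Taylor series agree along every interface, by the uniqueness in Lemma \ref{lem:hier}. One obtains a $C^\infty$ vacuum spacetime containing the wedge $\{u\geq0,v\leq1\}$ of $\g_1$ near $S_1$ and the opposite wedge of $\g_2$ near $S_2(f)$.
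\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}

\subsection{Three propositions}

Given profiles $\kappa_i\in C_c^\infty(I)$, finite in number, and $\vartheta=((k_i)_i,w_0,w_1,Y,f)$, let $z+\vartheta$ be obtained by adding $\sum\kappa_i(v)k_i(x)$ to $k^0$ and adding the other entries of $\vartheta$ to those of $z$. Assign the index $d=0$ to $k_i,w_0,w_1$, the index $d=1$ to $Y$, and $d=2$ to $f$.

\begin{proposition}[Ellipticity]\label{prop:ell}
Let $N\geq1$. Let $z$ be admissible, and suppose that the $\phi$ and $\phi'$ components of $\GG_N(z)$ vanish. Then $\vartheta\mapsto\GG_N(z+\vartheta)$ is a nonlinear differential operator on $\Sp$. Its components of weight $\omega$ have order at most $\omega+d$ in the unknowns of index $d$. For suitable profiles, its linearisation $\PP$ at $\vartheta=0$ has surjective principal symbol with respect to these orders.
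\end{proposition}

We record the standard consequences \cite{DN,Mor}. Fix $\ell>2N+2$, and put $\mathcal Y^\ell=\bigoplus H^{\ell-\omega}$, the sum being over the components of $Z_N$. The operator $\GG_N$ is a smooth map from a neighbourhood of $0$ in $\bigoplus H^{\ell+d}$ to $\mathcal Y^\ell$. Let $\Lambda$ act by $(1-\Delta_{\gac})^{2-d}$ on unknowns of index $d$, and put $\mathcal A=\Lambda\PP^*$. Then $\PP\mathcal A$ is formally self-adjoint and elliptic in the sense of Douglis and Nirenberg. Its kernel $\NN=\ker\PP^*$ is finite-dimensional and smooth, and
\begin{equation}\label{iso}
\PP\mathcal A:\ \mathcal X^\ell:=\NN^\perp\cap\bigoplus H^{\ell+\omega+4}\longrightarrow\NN^\perp\cap\mathcal Y^\ell\quad\text{is an isomorphism.}
\end{equation}
For small $\sigma\in\mathcal X^\ell$, the map $\sigma\mapsto\GG_N(z+\mathcal A\sigma)$ is a determined nonlinear elliptic operator. So $\sigma$ is smooth whenever its image is smooth. This persists when the operator is replaced by a nearby one with smooth coefficients.

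For $N\geq2$ and a tracefree tensor $\Theta$, let $\X_1+\Theta$ denote $\X_1$ with $y_N$ replaced by $y_N+\Theta$. Write $Z_N[k,\X]$ for the solution with seed $k$ and data $\X$ at $v=1$. The next proposition says that a change of $y_N$ can be imitated by a small change of the seed.

\begin{proposition}[Beams]\label{prop:beam}
Let $N\geq2$, and let $c$ range over a closed finite-dimensional ball $\mathcal B$. Let $k_c$ be a smooth family of seeds on $[1,1+5\eta]$ whose left solutions have $\phi>0$, and $\tr\chi>0$ on $\overline J\times\Sp$. Let $\Theta_c$ be any smooth family of tracefree tensors. Then there are smooth families $k_{c,n}$ such that, as $n\to\infty$:
\begin{enumerate}
\item $k_{c,n}-k_c$ is supported in $J$ and tends to $0$ in $C^{\max(1,N-2)}$, uniformly in $c$;
\item $Z_N[k_{c,n},\X_1]\to Z_N[k_c,\X_1+\Theta_c]$ in $C^\infty(\mathcal B\times[1+2\eta,1+5\eta]\times\Sp)$.
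\end{enumerate}
\end{proposition}

\begin{proposition}[First-order gluing]\label{prop:first}
Under the hypotheses of Theorem \ref{thm:main}(a) there is a configuration $z$ which is regular of order $1$ modulo $\OO_0$. Under those of Theorem \ref{thm:main}(b) there is one which is regular of order $1$ modulo $\{0\}$. In both cases $\|f\|_{C^{8}}+|\GG_1(z)|\lesssim\varepsilon$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:general}}

Let $N\geq2$, and let $z$ be regular of order $N-1$. We construct configurations $z_n$, regular of order $N$, which converge to $z$. The convergence is in $C^{\max(1,N-2)}$ for $k^-$, and in $H^\ell$ for the other entries, with $\ell$ as large as we like. We display the dependence of $\GG_N$ on $\X_1$.

\emph{Step 1: gluing with modified data.} Replacing $\X_1$ by $\X_1+\Theta$ does not change $\GG_{N-1}$. By \eqref{h5}, it changes the left solution by $u^Nq\,\Theta(v)/N!+O(u^{N+1})$, where $\nabla_v(\phi\Theta(v))=0$. Hence $y_N^\Psi$ changes by $(1+w_1)^{-N}\Psi^*\Theta(v)$, and this change is again transported by \eqref{h5}. So the $y_N$ component of $\GG_N$ changes by the image of $\Theta$ under a linear bijection of smooth sections. Choose $\Theta_0$ with
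$$o_0:=\GG_N(z;\X_1+\Theta_0)\in\OO .$$

\emph{Step 2: surjectivity.} Apply Proposition \ref{prop:ell} to the data $\X_1+\Theta_0$, and let $\PP,\mathcal A,\NN$ be as above. For $c=(\dot k^-,\dot k^0,\dot\Theta,\dot o)$, with the supports of Definition \ref{def:reg} and $\dot o\in\OO$, put
$$\FF(\sigma,c)=\GG_N\big(z+(\dot k^-,\dot k^0)+\mathcal A\sigma;\ \X_1+\Theta_0+\dot\Theta\big)-o_0-\dot o .$$
Suppose that an element of $\NN$ is orthogonal to all derivatives of $\FF$ at $0$ in the directions $c$. By Step 1, its $y_N$ component vanishes. It is then orthogonal to $\OO$ and to the range of $D\GG_{N-1}(z)$, so it is zero by regularity. We may therefore restrict $c$ to a space of dimension $\dim\NN$ on which $D_c\FF(0)$, followed by the projection to $\NN$, is bijective. By \eqref{iso}, $D\FF(0)$ is then an isomorphism onto $\mathcal Y^\ell$. Also $\FF(0)=0$.

\emph{Step 3: restoring the data.} Apply Proposition \ref{prop:beam} to $k_c=k^-+\dot k^-$ and $\Theta_c=\Theta_0+\dot\Theta$, for $c$ in a small ball. Define $\FF_n$ like $\FF$, but with left seed $k_{c,n}$ and the original data $\X_1$.

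The matching map sees the left solution only through its $N$-jet on $[1+2\eta,1+5\eta]\times\Sp$. Hence $\FF_n\to\FF$ in $C^1$ on a fixed neighbourhood of $0$. By the contraction principle, $\FF_n$ has for large $n$ a zero $(\sigma_n,c_n)\to0$ at which $D\FF_n$ is invertible. Elliptic regularity shows that $\sigma_n$ is smooth. The corresponding configuration $z_n$ has $\GG_N(z_n;\X_1)\in\OO$. It is regular of order $N$ because $D\FF_n$ is onto, and it converges to $z$ in the stated sense.

\emph{Step 4: the limit.} Perform this construction for $N=2,3,\dots$. At the $N$-th stage change $k^-$ by less than $2^{-N}\varepsilon'$ in $C^{\max(1,N-2)}$, and the other entries by less than $2^{-N}\varepsilon'$ in $C^{N+m+2}$. The configurations converge in $C^\infty$ to some $z_\infty$, which is admissible if $\varepsilon'$ is small. For each $N$ the condition $\GG_N\in\OO$ holds from the $N$-th stage on. It passes to the limit because $\OO$ is finite-dimensional. \qed

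\subsection{Proof of Theorem \ref{thm:main}}

Combine Proposition \ref{prop:first} with Theorem \ref{thm:general} and Section \ref{sec:match}. It remains to prove the last claim of (a). The map $o\mapsto\Q(\X_2(f)+o)-\Q(\X_2(f))$ is linear on $\OO_0$, and is $O(\varepsilon)$-close to the same map at Minkowski. The latter is bijective by \eqref{cons} below. \qed

\section{Ellipticity}\label{sec:ell}

\subsection{Linearised solutions on a plane wave}

Fix the background \eqref{pw} and a covector $\xi\neq0$. All perturbations carry a factor $e^{i\xi\cdot x}$, which we omit. Define $s(v)$ by $s'=\frac12|\xi|_q^2$. On tracefree tensors, $\partial_s$ means $(s')^{-1}\nabla_v$. Solutions like the following are classical; see \cite{ACMN}.

\begin{lemma}\label{lem:pw}
Let $\Phi=\sum_j\Phi_j(v)u^j/j!$ be a formal series of symmetric tracefree tensors with $\partial_u\partial_s\Phi+\Phi=0$. Define $\hh=\hh_\Phi$ by $\hh(\partial_u,\cdot)=0$ and
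\begin{equation}\label{hPhi}
\phi\,\hh_{AB}=\Phi_{AB},\qquad \phi\,\hh_{vA}=-i\xi^B\partial_s\Phi_{AB},\qquad \phi\,\hh_{vv}=\chi^{AB}\partial_s\Phi_{AB}-\xi^A\xi^B\partial_s^2\Phi_{AB}.
\end{equation}
Then $\hh$ solves the linearised vacuum equations.
\end{lemma}

\begin{proof}
For a tracefree tensor annihilating $\partial_u$, the divergence vanishes exactly when
\begin{equation}\label{div}
\partial_u\hh_{vA}=i\xi^B\hh_{AB},\qquad \partial_u\hh_{vv}=i\xi^A\hh_{vA}-\chi^{AB}\hh_{AB}.
\end{equation}
These equations hold for \eqref{hPhi}. So the linearised Ricci tensor is $E=-\frac12(\Box\hh+2\,\mathrm{Riem}*\hh)$.

Since $\partial_u$ is parallel, $E(\partial_u,\cdot)=0$. Take a frame $e_A$ which is parallel along $\partial_v$. Its covariant derivatives are multiples of $\partial_u$, and the curvature term has no $AB$ component. Hence $-2E_{AB}$ is obtained by applying the scalar wave operator $-2\phi^{-1}\partial_u\partial_v\phi-|\xi|^2$ to the frame components $\phi^{-1}\Phi_{AB}$. The result is zero.

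By the Bianchi identity $E$ satisfies \eqref{div}, so $\partial_u^2E=0$. Finally, $\Phi=\partial_u^2(\partial_s^2\Phi)$, the series $\partial_s^2\Phi$ is again a solution, and $\Phi\mapsto E$ commutes with $\partial_u$. Hence $E=0$.
\end{proof}

We put $\Phi_{j-1}=-\partial_s\Phi_j$ also for $j\leq0$. To bring $\hh_\Phi$ into the gauge \eqref{metric}, add $\Lie_X\g_0$, where
$$X=(f-uw')\partial_u+w\,\partial_v+(Y^A+iu\,w\,\xi^A)\partial_A$$
and $f,w,Y$ depend on $v$. Then $\Lie_X\g_0(\partial_u,\cdot)=0$, and the conditions at $u=0$ in \eqref{metric} become
\begin{equation}\label{gauge}
2f'=\hh_{vv},\qquad q_{AB}(Y^B)'=i\xi_Af-\hh_{vA},\qquad 2w''=-\partial_u\hh_{vv}\qquad(u=0).
\end{equation}
The solution $\hh_\Phi+\Lie_X\g_0$ has the following data on $u=0$:
\begin{equation}\label{data}
\begin{aligned}
\dot q&=\phi^{-1}\Phi_0+2w\chi+i(\xi\otimes Y+Y\otimes\xi),\\
(\tr\chi)^{\textstyle\cdot}&=(w\tr\chi)'-|\xi|^2f-i\xi^A\hh_{vA},\\
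\dot\zeta&=-\tfrac i2\phi^{-1}\Phi_0\cdot\xi-iw'\xi+iw\,\chi\cdot\xi,\\
\dot\chib&=\tfrac12\phi^{-1}\Phi_1-w\,\xi\otimes\xi,\qquad\qquad \dot y_j=\phi^{-1}\Phi_j\quad(j\geq2).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:onto}
At a given $v$, and with $\Phi_{-1}=0$ there, \eqref{data} defines a bijection from $(\Phi_0,\dots,\Phi_N,f,Y,w,w')$ to $(\dot q,(\tr\chi)^{\textstyle\cdot},\dot\zeta,\dot\chib,\dot y_2,\dots,\dot y_N)$.
\end{lemma}

\begin{proof}
Both spaces have dimension $2N+7$. Suppose that the image is zero. The last line of \eqref{data} gives $w=0$ and $\Phi_j=0$ for $j\geq1$. The first line then gives $\xi\cdot Y=0$ and $\phi^{-1}\Phi_0\cdot\xi=-i|\xi|^2Y$. The third line becomes $\frac12|\xi|^2Y+iw'\xi=0$. Since $Y\perp\xi$, we get $Y=0$, $w'=0$ and $\Phi_0=0$. The second line gives $f=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ell}}

\emph{Orders.} The metric on $\HH$ is degenerate along the generators. So $k^\Psi$, $\phi^\Psi$ and their $v$-derivatives depend smoothly on the values of $w_0,w_1$ and on the $1$-jet of $Y$. The null normals of the reparametrised sphere depend on the $1$-jet of $(w_0,w_1,Y)$. Hence $\zeta^\Psi$ depends on this $1$-jet, and by the Jacobi equation $\chib^\Psi$ and all $y_j^\Psi$ depend on the $2$-jet. In the same way, $k_f$ and $\X_2(f)$ depend on the $2$-jet of $f$.

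The hierarchy is a system of ordinary differential equations in $v$ for the angular jets at $x$. A component of weight $\omega$ involves at most $\omega-\omega'$ derivatives of a component of weight $\omega'$. This proves the claim on the orders.

\emph{The symbol.} A variation of $(w_0,w_1,Y)$, or of $f$, changes the metric by a Lie derivative which preserves \eqref{metric}. The formulas for it are homogeneous if $X^u,X^A,X^v$ have weights $-2,-1,0$. So the principal symbol at $(x_0,\xi)$ is computed by freezing, and is the linearised matching map on the plane wave. Its gauge parameters are two solutions of \eqref{gauge} with $\hh=0$:
\begin{itemize}
\item a field $X^-$ with $f=0$ and arbitrary $(Y,w,w')$, which gives the initial values at $v_*$ and the seed to the left of $I$;
\item a field $X^+$ with $Y=w=w'=0$ at $v=2$ and arbitrary $f$, which gives the target at $v=2$ and the seed to the right of $I$.
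\end{itemize}

We first allow all seeds in $I$. Let a value of the mismatch at $v=2$ be given. Transport it back to a point $v_0\in I$ by the linearised hierarchy with zero seed. By Lemma \ref{lem:onto}, there are $\Phi$ and a solution $X$ of \eqref{gauge} such that $\hh_\Phi+\Lie_X\g_0$ has these transported data, and zero seed, at $v_0$. Only finitely many derivatives of $\Phi_N$ at $v_0$ are prescribed. So we may take $\Phi$ to vanish on a neighbourhood of $[v_*,\inf I]$, where the component $f$ of $X$ is then a constant $f_0$.

Let $X^+$ have $f=-f_0$. On $[v_*,v_0]$ use the solution $\hh_\Phi+\Lie_{X+X^+}\g_0$. To the left of $I$ it has the form $\Lie_{X^-}\g_0$. On $[v_0,2]$ continue with the seed of $\Lie_{X^+}\g_0$. The resulting seed is continuous and piecewise smooth, and it produces the given mismatch.

The hierarchy involves only $k$ and $k'$, so smoothing the corner changes the mismatch arbitrarily little. The range over smooth seeds is thus a dense subspace of a finite-dimensional space, and is the whole space. Finitely many profiles suffice at $(x_0,\xi)$, and therefore near it. Compactness of the unit cotangent bundle completes the proof. \qed

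\section{Almost tangential beams}\label{sec:beams}

In this section we prove Proposition \ref{prop:beam}. A \emph{symbol} is a field depending on $\lambda\geq1$ which is bounded, with all its derivatives, uniformly in $\lambda$. We identify tensors along a generator by $\nabla_v$.

For $\xi\neq0$ complete $e_1=\xi/|\xi|$ to a $q$-orthonormal frame $(e_1,e_2)$, and put
$$E_+=e_1\otimes e_1-e_2\otimes e_2,\qquad E_\times=e_1\otimes e_2+e_2\otimes e_1 .$$
Let $\mathcal R_\xi$ be the reflection of the plane of tracefree tensors which fixes $E_+$ and reverses $E_\times$. The effect of a beam is governed by
\begin{equation}\label{W}
W(v,x,\xi)=\frac1{\phi\,s'}\Big(\mathcal R_\xi\chih-\tfrac12\tr\chi\,E_+\Big).
\end{equation}

\subsection{A beam on a plane wave}

\begin{lemma}\label{lem:dust}
Consider the background \eqref{pw}, and a real tracefree tensor $A(v)$ with compact support in $J$. There is a symbol $a(v)$, supported in $\supp A$, with the following property. Add $\delta\lambda^{-1}\operatorname{Re}(a\,e^{i\lambda(s+\xi\cdot x)})$ to the seed, keeping the data at $v=1$. Then, to the right of $J$, the $x$-average of the coefficient of $\delta^2$ in $\phi y_N$ is
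\begin{equation}\label{V}
\frac18\int|A|^2\,\partial_s^{N-2}W\,ds+O(\lambda^{-1}).
\end{equation}
The construction and the error bound are smooth in any parameters.
\end{lemma}

\begin{proof}
We work modulo $O(\lambda^{-\infty})$. All bounds hold for each Taylor coefficient in $u$.

\emph{First order.} Apply Lemma \ref{lem:pw} with $\lambda\xi$ in place of $\xi$, but keep $s$ defined by $\xi$. The equation is then $\partial_u\partial_s\Phi+\lambda^2\Phi=0$. The ansatz $\Phi=\lambda^{-1}e^{i\lambda(s+u)}A_\lambda$ gives
$$(\partial_u+\partial_s)A_\lambda=i\lambda^{-1}\partial_u\partial_sA_\lambda .$$
Solve this in powers of $\lambda^{-1}$ and $u$, with $A_\lambda=A$ at $u=0$. The solution is a symbol supported in $\supp A$, and $A_\lambda=A(s-u)+O(\lambda^{-1})$. Put $\theta=s+u+\xi\cdot x$, so that $d\theta$ is null. By \eqref{hPhi},
$$\hh:=\operatorname{Re}\hh_\Phi=\lambda^{-1}\operatorname{Re}\big(e^{i\lambda\theta}(\mathbf b+O(\lambda^{-1}))\big).$$
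Here $\mathbf b$ is real and tracefree, annihilates $\partial_u$ and $\nabla\theta$, and satisfies $|\mathbf b|^2=\phi^{-2}|A(s-u)|^2$.

Solve \eqref{gauge} by repeated integration by parts in $v$. This gives $f,Y,w$ of the form $\lambda^{-2}e^{i\lambda(s+\xi\cdot x)}$ times symbols supported in $\supp A$. Let $X$ be the real part of the corresponding vector field. By \eqref{data}, the seed of $\hh+\Lie_X\g_0$ has the form in the statement, and this defines $a$. By uniqueness, $\hh+\Lie_X\g_0$ is the coefficient of $\delta$ in the perturbed solution.

\emph{Second order.} Apply $\exp(-\delta\Lie_X)$ to the perturbed solution. This changes nothing outside $\supp A$, and makes the coefficient of $\delta$ equal to $\hh$. Let $\mathbf p$ be the $x$-average of the new coefficient of $\delta^2$. Its linearised Ricci tensor $T$ is minus the average of the quadratic part of $\Ric(\g_0+\hh)$. Averaging removes the factors $e^{\pm2i\lambda\theta}$, and leaves Isaacson's formula \cite{Isa}:
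$$T=\rho\,d\theta\otimes d\theta+O(\lambda^{-1}),\qquad \rho=\tfrac18\phi^{-2}|A(s-u)|^2 .$$
To check the constant, note that the leading term is algebraic in $\mathbf b$ and $d\theta$. It can thus be read off from the metric $-2\,du\,dv+(\delta_{AB}+\lambda^{-1}\mathbf b_{AB}\cos\lambda v)dx^Adx^B$. Its only Ricci component is $R_{vv}$, with quadratic part $|\mathbf b|^2(\frac14\sin^2\lambda v-\frac12\cos^2\lambda v)$.

By integrating in $u$ we find an $x$-independent linear gauge transformation, trivial outside $\supp A$, after which $\mathbf p(\partial_u,\cdot)=0$. Let $\Gamma$ be the endomorphism $q^{AC}\mathbf p_{CB}$. The two equations \eqref{xind} of the appendix give
$$\nabla_v\big(\phi\,\partial_u^N\widehat\Gamma\big)=\phi\big(\partial_u^{N-1}\widehat T+\chih\,\partial_u^{N-2}T_{uu}\big).$$
Outside $\supp A$, the tensor $\partial_u^N\widehat\Gamma|_{u=0}$ is the averaged coefficient of $\delta^2$ in $y_N$. To leading order, $T_{uu}=\rho$ and $\widehat T=\rho\,s'E_+$. Also $\partial_u=-\partial_s$ on $|A(s-u)|^2$. Integrating by parts, the leading term of the jump of $\phi\,\partial_u^N\widehat\Gamma$ across $J$ is
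$$\frac18\int|A|^2\,\partial_s^{N-2}\Big(\frac1{s'}\big(\nabla_v(\phi^{-1}E_+)+\phi^{-1}\chih\big)\Big)\,ds .$$
Finally, $\nabla_v\xi=-\chi\cdot\xi$ gives $\nabla_vE_+=-2\chi(e_1,e_2)E_\times$. Therefore
$$\nabla_v(\phi^{-1}E_+)+\phi^{-1}\chih=\phi^{-1}\big(\mathcal R_\xi\chih-\tfrac12\tr\chi\,E_+\big),$$
which proves \eqref{V}.
\end{proof}

\subsection{Beams on $\HH$}

Return to the family $k_c$. Take finitely many real tracefree tensors $A_i(c,v,x)$, supported in pairwise disjoint compact subintervals of $J$. Take functions $\theta_i(x)$, defined near the angular supports of the $A_i$, with $\xi_i=d\theta_i\neq0$. Put $s_i=\frac12\int_1^v|\xi_i|_q^2\,dv$ and $W_i=W(v,x,\xi_i)$.

\begin{lemma}\label{lem:beam}
There are smooth families $k_{c,\lambda}$ such that $k_{c,\lambda}-k_c$ is supported in $J$ and tends to $0$ in $C^{N-1}$ as $\lambda\to\infty$, uniformly in $c$. On $\mathcal B\times[1+2\eta,1+5\eta]\times\Sp$, the fields $Z_N[k_{c,\lambda},\X_1]$ converge in $C^\infty$. The limit is $Z_N[k_c,\X_1]$ with $\phi y_N$ increased by the parallel tensor
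$$\sum_i\frac18\int|A_i|^2\,\partial_{s_i}^{N-2}W_i\,ds_i .$$
\end{lemma}

\begin{proof}
Let $a_i(c,v,x)$ be the symbol given by Lemma \ref{lem:dust} for the plane wave frozen at $(c,x)$. Put
$$k_{c,\lambda}=k_c+\delta\lambda^{-1}\sum_i\operatorname{Re}\big(a_i\,e^{i\lambda(s_i+M\theta_i)}\big),\qquad M=\lambda^{2N+1},\quad\delta=M^{-N}.$$
The $C^{N-1}$ norm of the perturbation is $O(\delta\lambda^{-1}(\lambda M)^{N-1})=O(\lambda^{N-2}/M)$, which tends to $0$.

Divide each quantity of weight $\omega$ by $(\lambda M)^\omega$, and each angular derivative by $\lambda M$. The rescaled hierarchy has uniformly bounded coefficients. The perturbations of $k$ and $k'$ are $\delta$ times oscillating symbols. Regard $\delta$ as an independent parameter for the moment, and expand the rescaled solution in powers of $\delta$.

\emph{The coefficients.} We claim that, modulo $O(\lambda^{-\infty})$, the coefficient of $\delta^m$ is the sum of a symbol and of terms
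$$(\text{symbol supported in }\supp A_i)\cdot e^{in\lambda(s_i+M\theta_i)},\qquad 0<|n|\leq m .$$
For $m=1$ only the oscillating terms occur. This follows by induction on $m$ and on the position in the hierarchy. Such sums are preserved by products and by rescaled angular derivatives. Each coefficient solves a linear ordinary differential equation in $v$, with smooth coefficients independent of $\lambda$ and a source of this form. The $v$-derivative of the phase is $n\lambda s_i'$, and $s_i'$ is bounded below. So, by repeated integration by parts, an oscillating source has a solution of the same form and support, modulo $O(\lambda^{-\infty})$. The claim follows. In particular, nothing oscillates to the right of $J$.

\emph{The remainder.} Differentiate the rescaled hierarchy in $\delta$ and apply Gr\"onwall's inequality successively. This bounds the Taylor remainder after order $m_0$ by $O(\delta^{m_0+1})$, in norms where derivatives in $(c,x)$ are divided by $\lambda M$. Since $\delta=M^{-N}$, the remainder is negligible in any given unscaled norm once $m_0$ is large. To the right of $J$, derivatives in $v$ are controlled by the equations.

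\emph{The limit.} To the right of $J$, a component of weight $\omega$ has therefore changed by
$$(\lambda M)^\omega\big(\delta^2Z^{[2]}+O(\delta^3)\big)+o(1)$$
in every $C^m$ norm, where $Z^{[2]}$ is a symbol. This tends to $0$ for $\omega\leq2N-2$, which covers every component except $y_N$. For $y_N$ it equals $\lambda^{2N}Z^{[2]}+o(1)$.

A rescaled angular derivative acts on the $n$-th harmonic as multiplication by $in\xi_i$, up to $O(M^{-1})$. Rescaled background quantities of positive weight are also $O(M^{-1})$. So freezing changes $Z^{[2]}$ by $O(M^{-1})$, and $\lambda^{2N}/M\to0$. After freezing, $\lambda^{2N}Z^{[2]}$ is the averaged coefficient of $\delta^2$ in Lemma \ref{lem:dust}. The contributions of different beams add, because their first-order terms have disjoint supports. Formula \eqref{V} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:beam}}

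Lemma \ref{lem:beam} produces only positive combinations of the values of $\partial_s^{N-2}W$. We therefore need the following property.

\smallskip
\noindent(S) \emph{For every $(c,x)$ there is $v\in J$ such that the tensors $\partial_s^{N-2}W(c,v,x,\xi)$, $\xi\neq0$, do not all lie in a closed half-plane bounded by a line through $0$.}
\smallskip

\emph{Step 1: arranging} (S). Identify tracefree tensors with complex numbers, so that $E_+=e^{2i\alpha}$ when $\xi$ has angle $\alpha$. Then $\mathcal R_\xi\chih=\overline{\chih}\,e^{4i\alpha}$.

For $N=2$, the tensor $W$ is a positive multiple of $\overline{\chih}\,e^{4i\alpha}-\frac12\tr\chi\,e^{2i\alpha}$. A nonzero real linear functional of this curve has mean zero in $\alpha$. It is not identically zero, because $\tr\chi\neq0$. So it changes sign, and (S) holds.

For $N\geq3$ and $|\xi|=1$, \eqref{W} and \eqref{h1} give
\begin{equation}\label{top}
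\partial_s^{N-2}W=2^{N-1}\phi^{-1}\,\mathcal R_\xi\big(\nabla_v^{N-2}\chih\big)+\dots,
\end{equation}
where the omitted terms depend only on $\phi$, $\phi'$ and $\partial_v^ik$ for $i\leq N-2$. Choose finitely many tracefree tensors $\Xi_l(x)$ without a common zero, and distinct points $v_l\in J$. Choose $\beta\in C_c^\infty(\R)$ with $\beta^{(N-1)}(0)=1$, and put
$$k_c^\nu=k_c+\nu^{3/2-N}\sum_l\beta\big(\nu(v-v_l)\big)\,\Xi_l(x).$$
As $\nu\to\infty$, the perturbation tends to $0$ with $N-2\geq1$ derivatives in $v$ and any number of angular derivatives. At $v_l$ its $(N-1)$-th derivative in $v$ is $\nu^{1/2}\Xi_l$.

For every $(c,x)$ there is thus an $l$ with $|\nabla_v^{N-2}\chih|\gtrsim\nu^{1/2}$ at $v_l$. As $\xi$ rotates, the first term of \eqref{top} traces a circle about $0$ of radius $\gtrsim\nu^{1/2}$. The other terms stay bounded. So (S) holds for $k_c^\nu$ when $\nu$ is large.

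Moreover, $Z_N[k_c^\nu,\X_1+\Theta_c]\to Z_N[k_c,\X_1+\Theta_c]$ in $C^\infty$ to the right of $J$, because the hierarchy involves only $k$ and $k'$. By a diagonal argument it suffices to prove the proposition for families satisfying (S).

\emph{Step 2: choosing the amplitudes.} By \eqref{h5}, passing from $\X_1$ to $\X_1+\Theta_c$ increases $\phi y_N$ by the parallel tensor $\Theta_c^*$ with initial value $\phi\Theta_c$. We must write $\Theta_c^*$ in the form of Lemma \ref{lem:beam}.

Fix $(c_1,x_1)$, and take $v$ as in (S). Finitely many covectors give values of $\partial_s^{N-2}W$ whose positive combinations fill the plane. Extend these covectors to differentials $d\theta_i$ near $x_1$. Positive spanning is an open condition. So there are a neighbourhood $U$ of $(c_1,x_1)$ and an interval $J_U\subset J$ with the following property. For any nonzero $\beta_i\in C_c^\infty(J_U)$, the tensors
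$$V_i=\int\beta_i^2\,\partial_{s_i}^{N-2}W_i\,ds_i$$
positively span the plane at every point of $U$. Consequently $\Theta_c^*=\sum\alpha_iV_i$ on $U$ with smooth $\alpha_i>0$. Indeed, such coefficients exist locally and can be patched by a partition of unity.

Cover $\mathcal B\times\Sp$ by finitely many such $U$. Take cutoffs $\varrho_U$ with $\sum\varrho_U^2=1$, and choose all the $\beta_i$ with supports in pairwise disjoint intervals. Since $|E_+|^2=2$, the amplitudes $A_{U,i}=2\varrho_U\alpha_i^{1/2}\beta_iE_+$ produce exactly $\Theta_c^*$ in Lemma \ref{lem:beam}. \qed

\section{First-order gluing near Minkowski}\label{sec:first}

In this section $\nabla$, $\Div$ and $\Delta$ refer to $\gac$. Let $\GG^\mfm$ be the map $\GG_1$ for Minkowski data, with $k^-=0$. It vanishes at the zero configuration. Let $\PP$ be its linearisation as in Proposition \ref{prop:ell}, where we include a profile $\kappa_1$ with $\int v\kappa_1\,dv\neq0$.

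\subsection{Conservation laws}

Let $h,\psi,\zeta,m,\underline\sigma$ denote the variations of $k,\phi,\zeta,\phi^2\tr\chib$ and of the endomorphism $\widehat{\chib}$. With sources $\rho,j,\tau$ added for later use, \eqref{h1}--\eqref{h4} linearise to
\begin{equation}\label{lin}
\begin{aligned}
\psi''&=-\tfrac12v\rho,&(v^2\zeta)'&=\tfrac12v^2\Div h'-v^2\nabla(\psi/v)'-v^2j,\\
(v\underline\sigma)'&=\tfrac14h'-v^{-1}\tf{\nabla\zeta},&m'&=-\tfrac12\Div\Div h+v^{-1}\Delta\psi-\Div\zeta+\tau .
\end{aligned}
\end{equation}
Put $p=\psi-v\psi'$. The linearisations of $\mathfrak B$ and $\mathfrak M$, and one further quantity, are
\begin{equation}\label{cons}
\begin{aligned}
\dot{\mathfrak B}&=v^2\zeta-v\nabla p,\\
\dot{\mathfrak M}&=m+p-\Delta\psi-v^{-1}\Div\dot{\mathfrak B}+\tfrac12v\Div\Div h,\\
\mathcal S&=v\underline\sigma-\tfrac14h+\tfrac14\tf{\nabla\Div h}-\tfrac12v^{-2}\tf{\nabla\dot{\mathfrak B}}-v^{-1}\tf{\nabla^2p}.
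\end{aligned}
\end{equation}
Differentiating and using \eqref{lin},
\begin{equation}\label{flux}
\dot{\mathfrak B}'=\tfrac12v^2\Div h'-v^2j-\tfrac12v^3\nabla\rho,\qquad \dot{\mathfrak M}'=\tau+\tfrac12v^2\rho+v\Div j+\tfrac12v^2\Delta\rho .
\end{equation}
Without sources, $p$, $\psi'$, $\dot{\mathfrak M}$, $\mathcal S$ and the $l=1$ part of $\dot{\mathfrak B}$ are independent of $v$. In particular the linearised charges $\dot\Q$ are conserved. These are the first-order conservation laws of \cite{ACR2}, written in our gauge.

\begin{lemma}\label{lem:coker}
The range of $\PP$ in $\mathcal Y^\ell$ is the kernel of $\dot\Q$.
\end{lemma}

\begin{proof}
The seeds agree at $v=2$, so the mismatch is determined by its values of $(p,\psi',\dot{\mathfrak B},\dot{\mathfrak M},\mathcal S)$. For a gauge perturbation the curvature vanishes. The Codazzi and Gauss equations then give $\dot{\mathfrak B}=\frac12v^3\Div h'$ and $\dot{\mathfrak M}=-v^{-1}\Div\dot{\mathfrak B}$.

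For the perturbation $f$ we have $h'=2v^{-2}\tf{\nabla^2f}$. So $\dot{\mathfrak B}$ has no $l=1$ part, and $\dot{\mathfrak M}=-\frac12\Delta(\Delta+2)f$.

For the reparametrisation, with $w=w_0+(v-v_*)w_1$, we have
$$h=2\tf{\nabla Y},\qquad\psi=w+\tfrac12v\Div Y,\qquad\underline\sigma=v^{-2}\tf{\nabla^2w}.$$
So $\dot{\mathfrak B}=\dot{\mathfrak M}=0$, $p=w_0-v_*w_1$ and $\psi'=w_1+\frac12\Div Y$. On a mode $l\geq2$ we have $\Div h=(2-l(l+1))Y$, and hence
$$\mathcal S=\tf{\nabla^2\psi'}\pm\tfrac14l(l+1)\tf{\nabla Y}.$$
The sign is $+$ for gradients and $-$ for rotated gradients.

It follows that $\dot\Q\circ\PP=0$. Conversely, take a mismatch which is a finite sum of spherical harmonics and has $\dot\Q=0$. Choose $f$ to match $\dot{\mathfrak M}$. Then choose $Y,w_1,w_0$ to match $\mathcal S,\psi',p$. Finally choose $k_1$ to match $\dot{\mathfrak B}$, which it changes by $-(\int v\kappa_1\,dv)\Div k_1$. Such mismatches are dense in the kernel of $\dot\Q$, and the range is closed by \eqref{iso}.
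\end{proof}

\subsection{The second variation of the charges}

\begin{lemma}\label{lem:second}
Let $v_0\in I$ and $x_0\in\Sp$, and let $\pi$ not be a non-negative multiple of $x_0$. There is a seed $h$, supported in an arbitrarily short interval about $v_0$, whose linearised solution vanishes outside that interval. It can be chosen so that $\GG^\mfm(k^0=th)=t^2\mathcal Z+O(t^3)$, with $\dot\Q(\mathcal Z)$ arbitrarily close to $\mathbf q(v_0,x_0,\pi)$.
\end{lemma}

\begin{proof}
Let $A(v,x)$ be tracefree and supported near $(v_0,x_0)$. Let $\theta=v+\theta_0(x)$ and $\xi=\nabla\theta_0$, and put
$$h=\lambda^{-2}v^{-1}(A\sin\lambda\theta)' .$$
Since $\int vh\,dv=0$, the quantity $\dot{\mathfrak B}$ vanishes beyond the support. By the conservation laws, so does the whole linearised solution. On the support, $\psi=0$ and $\zeta=\frac12\Div h+O(\lambda^{-1})$.

We expand \eqref{h1}--\eqref{h3} to second order. For $\Div\chih$ we use the expression $\phi^{-2}\nabla_B(\phi^2\chih^B_A)-\frac12\chih^{BC}\nabla_Aq_{BC}$. We also use that $K_\gamma-1$, for $\gamma=\gac e^k$, is the divergence of an expression linear in $\nabla k$. The coefficients of $t^2$ in $\phi,\zeta,\phi^2\tr\chib$ then solve \eqref{lin} with zero seed and with sources
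$$\rho=\tfrac14|h'|^2,\qquad j=\tfrac14h'\cdot\nabla h+\Div O(\lambda^{-1}),\qquad\tau=|\zeta|^2+\Div O(\lambda^{-1}).$$
As $\lambda\to\infty$, these converge as distributions to $\rho_0$, $\rho_0\xi$ and $\frac12\rho_0|\xi|^2$, where $\rho_0=|A|^2/(8v^2)$. Integrate \eqref{flux} against the test fields that define $\Q$. This gives
$$\dot\Q(\mathcal Z)\to\iint\rho_0\;\mathbf q\big(v,\,x,\,\tfrac12(|\xi|^2-v^2)x-v\xi\big)\,d\mu_{\gac}\,dv ,$$
where we used that the momentum displayed has length $\frac12(|\xi|^2+v^2)$. As $\xi$ varies in $T_x\Sp$, this momentum takes every direction except $x$. Choose $\xi(x_0)$ accordingly, concentrate and normalise $A$, and then take $\lambda$ large.
\end{proof}

\subsection{Proof of Proposition \ref{prop:first}}

Choose $k^-$ with the Taylor series of $\X_1$, vanishing for $v\geq1+\eta$, such that $k^-$ and $(k^-)'$ are $O(\varepsilon)$ in $C^r(\Sp)$ uniformly in $v$. This is possible because in Borel's construction the terms of order $\geq2$ can be made arbitrarily small in this norm. Let $\GG$ be $\GG_1$ as a function of the remaining entries, and fix $\ell=10$.

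The map $\GG$ is built from the data by compositions, by solving ordinary differential equations, and by a fixed number of differentiations. So, if $r$ is large enough, $\|\GG-\GG^\mfm\|_{C^1}\lesssim\varepsilon$ on a fixed ball about $0$, as maps into $\mathcal Y^\ell$.

\emph{Part} (a). By \eqref{cons}, $\dot\Q$ is bijective on $\OO_0$. By Lemma \ref{lem:coker} and \eqref{iso}, the map $(\sigma,o)\mapsto\PP\mathcal A\sigma-o$ is then an isomorphism from $\mathcal X^\ell\times\OO_0$ to $\mathcal Y^\ell$. So $\GG(\mathcal A\sigma)=o$ has a solution of size $O(\varepsilon)$, at which the linearisation is invertible. This solution is smooth by elliptic regularity. It gives the required configuration.

\emph{Part} (b). Choose finitely many generators $\mathbf q(v_i,x_i,\pi_i)$ whose convex cone contains $\mathcal K$ in its interior. This condition is open, so we may assume that the $v_i$ are distinct and that no $\pi_i$ is a non-negative multiple of $x_i$. Fix $\eta$ so small that all $v_i$ lie in $I$.

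Lemma \ref{lem:second} gives seeds $h_i$ with disjoint supports, and sections $\mathcal Z_i$, such that the $\dot\Q(\mathcal Z_i)$ span $\R^{10}$. Moreover, every element of $\mathcal K$ equals $\sum\alpha_i\dot\Q(\mathcal Z_i)$ with $C^{-1}\leq\alpha_i\leq C$, where $C$ depends only on $\mathcal K$ and these choices. The linearised solutions have disjoint supports, so there are no cross terms at second order. Hence
$$\GG\Big(\vartheta+\sum t_ih_i\Big)=\GG(0)+\PP\vartheta+\sum t_i^2\mathcal Z_i+\mathcal E(\vartheta,t),$$
where $\mathcal E(0,0)=0$, $\|D_\vartheta\mathcal E\|\lesssim\varepsilon+\|\vartheta\|+|t|$ and $\|D_t\mathcal E\|\lesssim\varepsilon+\|\vartheta\|+|t|^2$.

Let $\Delta\Q=\Q(\X_2(0))-\Q(\X_1)$. Since $\Delta\Q=O(\varepsilon)$ and $0\notin\mathcal K$, we have $\mu\lesssim\varepsilon$. Conservation of the linearised charges gives $\dot\Q(\GG(0))=-\Delta\Q+O(\varepsilon^2)$. Choose $\sigma_*=O(\varepsilon)$ with $o_*:=\GG(0)+\PP\mathcal A\sigma_*\in\OO_0$.

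Substitute $\vartheta=\mathcal A(\sigma_*+\mu\sigma)$ and $t_i=(\mu\alpha_i)^{1/2}$. For bounded $\sigma$, and for $\alpha_i$ in a compact subset of $(0,\infty)$, we obtain in $C^1$
$$\mu^{-1}\GG=\mu^{-1}o_*+\PP\mathcal A\sigma+\sum\alpha_i\mathcal Z_i+O\big(\varepsilon^2\mu^{-1}+\varepsilon\mu^{-1/2}+\mu^{1/2}\big).$$
The error is $O(c_0^{1/2})$, and $\dot\Q(\mu^{-1}o_*)$ is within $O(c_0)$ of $-\mathcal K$. By Lemma \ref{lem:coker}, the affine part therefore has a bounded zero with $(2C)^{-1}\leq\alpha_i\leq2C$. Its linear part is a fixed surjection.

For small $c_0$, the contraction principle gives a zero of $\GG$ with surjective linearisation and with $\vartheta=O(\varepsilon)$. It is smooth by elliptic regularity, and so is regular of order $1$ modulo $\{0\}$. \qed

\appendix

\section{The hierarchy in Gaussian null coordinates}\label{app}

We prove Lemma \ref{lem:hier}. Equations \eqref{h1}--\eqref{h4} are $R_{vv}=R_{vA}=R_{AB}=0$ at $u=0$. They are the null structure equations of \cite[Chapter 1]{Chr} with $\Omega=1$, where $\underline L$ is twice ours. For the metric \eqref{metric},
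\begin{gather*}
R_{uu}=-\tfrac12\tr(q^{-1}\partial_u^2q)+\tfrac14\tr\big((q^{-1}\partial_uq)^2\big),\qquad R_{uA}=-\tfrac12q_{AB}\partial_u^2b^B+\dots,\\
R_{uv}=-\tfrac12\partial_u^2F+\dots,\qquad R_{AB}=\partial_u\partial_vq_{AB}+\dots.
\end{gather*}
Each term is a polynomial in $q^{\pm1},b,F$ and their derivatives, and contains exactly two derivatives. Under the boost $(u,v)\mapsto(cu,v/c)$, the objects $\partial_v,b,F,\partial_u$ have degrees $1,1,2,-1$. The four components above have degree $\leq0$. So $v$-derivatives enter them only through $\partial_u\partial_vq$ and $\partial_vq\,\partial_uq$.

Under the scaling of Section \ref{sec:prelim}, the $j$-th Taylor coefficients $q_j,b_j,F_j$ have weights $2j$, $2j-1$ and $2j-2$. All nonzero ones have non-negative weight. The components $R_{uu},R_{uA},R_{uv},R_{AB}$ have weights $4,3,2,2$, and each $u$-derivative adds $2$.

Let $j\geq2$. The coefficients of $u^{j-2}$ in $R_{uv}$, $R_{uA}$ and $R_{uu}$ determine, in turn, $F_j$, $b_j$ and the trace of $q_j$ from earlier quantities. The coefficient of $u^{j-1}$ in the tracefree part of $R_{AB}$ is then a transport equation for $y_j$. We eliminate $\partial_vq_i$, $1\leq i<j$, by the earlier equations. By homogeneity, $y_j$ enters its own equation linearly, without angular derivatives, and with coefficients of weight $0$.

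These coefficients can be read off from $x$-independent metrics. For such metrics, up to terms quadratic in $F$, $b$ and $\partial_uq$,
$$q^{AC}R_{CB}=\frac1{2\sqrt{\det q}}\Big(\partial_u\big(\sqrt{\det q}\;q^{-1}\partial_vq\big)+\partial_v\big(\sqrt{\det q}\;q^{-1}\partial_uq\big)\Big)^A{}_B .$$
This does not use the conditions at $u=0$ in \eqref{metric}. Linearising about \eqref{pw}, with $\dot q=q\Gamma$, gives
\begin{equation}\label{xind}
\dot R_{uu}=-\tfrac12\partial_u^2\tr\Gamma,\qquad \tf{\dot R_{AB}}=\partial_u\Big(\phi^{-1}\nabla_v(\phi\widehat\Gamma)+\tfrac12(\tr\Gamma)\,\chih\Big).
\end{equation}
This proves \eqref{h5} and uniqueness.

It remains to check the equations that have not been used. The series just constructed has $R_{uu}=R_{uA}=R_{uv}=0$ and $R_{AB}=\frac12R\,q_{AB}$, where $R$ is its scalar curvature. The $u$ component of the contracted Bianchi identity is $\partial_uR=-\tr\chib\,R$. Since $R=0$ at $u=0$, we get $R=0$. The $A$ and $v$ components then give, in turn, $\partial_u(\sqrt{\det q}\,R_{vA})=0$ and $\partial_u(\sqrt{\det q}\,R_{vv})=0$. Both quantities vanish at $u=0$, so the series is Ricci flat. \qed

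\end{document}
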